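\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Heis}{\operatorname{Heis}}
\newcommand{\head}[1]{\smallskip\noindent{\bf\boldmath #1}\ }
\newcommand{\qed}{\hfill\rule{2mm}{2.5mm}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\numberwithin{equation}{section}

\title{\bf On Ihara's question for curves}
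\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The absolute Galois group of $\Q$ acts on the geometric fundamental groups of
varieties over $\Q$, compatibly with all morphisms. Ihara asked if there are
any other such symmetries, and Pop showed there are none, using varieties of
dimension two or more. We show that curves suffice, and even that the covers
of $\mathbb{P}^1-\{0,1,\infty\}$ suffice. The result persists when each
fundamental group is replaced by a finite $\ell$-group of class two, while for
homology mod $\ell$ one obtains the group ring of the Galois group. The proofs
rest on composing Belyi polynomials with postcritically finite ones.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a variety over $\Q$, and let $\pi(X)=\pi_1(X_{\Qbar})$ be its
geometric fundamental group, the profinite completion of $\pi_1(X(\C))$.
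(Throughout, varieties are smooth, quasiprojective and geometrically
connected.) A morphism $f:Y\to X$ induces a homomorphism
$f_*:\pi(Y)\to\pi(X)$, defined up to conjugation.

Given a category $\cV$ of varieties over $\Q$, let $\Aut(\pi|\cV)$ be the group
of families $\sigma=(\sigma_X)$, with $\sigma_X\in\Out\pi(X)$, such that
\[
  \sigma_X\circ f_*=f_*\circ\sigma_Y
\]
up to conjugation, for every $f:Y\to X$ in $\cV$. The outer action of
$G=\Gal(\Qbar/\Q)$ on fundamental groups gives a homomorphism
\[
  \rho:G\to\Aut(\pi|\cV).
\]

Following Grothendieck's proposal to describe $G$ through its geometric actions
\cite{Gr}, Ihara asked, and Oda and Matsumoto conjectured, that $\rho$ is an
isomorphism when $\cV$ consists of all varieties. This was proved by Pop
\cite{Pop}, and the problem since has been to see how small $\cV$ can be made.
It is enough to take the open subsets of a suitable surface, with some maps to
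the thrice-punctured sphere \cite{Pop}, or complements of line arrangements in
the plane \cite{PT}. There is also a version mod $\ell$, which uses varieties of
dimension at least five \cite{To}.

All of these results need dimension two or more, since they recover geometry
from the commutation relations in $\pi(X)$. The fundamental group of an affine
curve is free, and to our knowledge Ihara's question has remained open for
curves. In this paper we answer it.

Let $T=\A^1-\{0,1\}$. Let $\cD$ be the category of geometrically connected
finite \'etale covers $X\to T$ over $\Q$, with the $\Q$-morphisms over $T$ as
its arrows. The objects of $\cD$ are dessins d'enfants with a model over $\Q$.

\begin{theorem}\label{thm:main}
The map $\rho:G\to\Aut(\pi|\cD)$ is an isomorphism.
\end{theorem}

Only a small part of $\pi(X)$ is needed. Fix a prime $\ell$, write
$\pi=\pi(X)$, and let
\[
  \pi^c(X)=
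  \begin{cases}
    \pi/\pi^\ell[\pi,[\pi,\pi]] & \text{if $\ell$ is odd,}\\
    \pi/\pi^4[\pi,\pi]^2[\pi,[\pi,\pi]] & \text{if $\ell=2$.}
  \end{cases}
\]
This finite group is a central extension of $H_1(X)=H_1(X(\C),\F)$ by a vector
space over $\F$. The group $\Aut(\pi^c|\cV)$ is defined as before.

\begin{theorem}\label{thm:two}
For every prime $\ell$, the map $G\to\Aut(\pi^c|\cD)$ is an isomorphism.
\end{theorem}

One cannot pass further to homology, and we can say exactly what goes wrong.
Let $\Lambda=\F[[G]]$ be the completed group ring, and let $\End(H_1|\cV)$ be
the ring of families of linear maps $\sigma_X:H_1(X)\to H_1(X)$ that commute
with the morphisms of $\cV$.

\begin{theorem}\label{thm:ring}
The natural map $\Lambda\to\End(H_1|\cD)$ is an isomorphism.
\end{theorem}

We prove these results in reverse order. Theorem \ref{thm:ring} attaches to any
symmetry an element of $\Lambda$ (\S\ref{sec:ring}). Commutators force this
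element to lie in $G$, and a symmetry that is trivial on homology turns out to
be trivial (\S\S\ref{sec:comm}--\ref{sec:full}).

The geometric input (\S\ref{sec:belyi}) is adapted from DeMarco, Koch and
McMullen \cite{DKM}, who realize any finite set of algebraic numbers as the
postcritical set of a composition $g\circ\beta$. There a Belyi polynomial
$\beta$ absorbs the given set, which leaves $g$ free to meet a second
requirement. For us $\beta$ absorbs a union of Galois orbits, and the outer
factor makes the result independent of any covers given in advance.

In \S\ref{sec:other} we carry the argument over to other fields.

\begin{theorem}\label{thm:fields}
Let $k$ be a field of characteristic zero. Theorems \ref{thm:main},
\ref{thm:two} and \ref{thm:ring} remain true with $G=\Gal(\overline k/k)$, and
with $\cD$ replaced by the category of all curves and nonconstant morphisms
over $k$.
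\end{theorem}

The original conjecture follows at once, so we also obtain a short proof of
Pop's theorem. The finer results of \cite{Pop}, \cite{PT} and \cite{To} concern
categories that do not contain $\cD$, and they are not consequences of ours.
Nor do we decide if $G$ is the Grothendieck--Teichm\"uller group \cite{Ih},
which is not known to fix every dessin defined over $\Q$.

Our proofs use curves of unbounded genus, and they leave open:

\begin{quest}
Is $\rho$ an isomorphism for the category of curves of genus zero over $\Q$?
\end{quest}

\section{Belyi polynomials with prescribed punctures}
\label{sec:belyi}

In this section we show that a copy of the regular representation of any finite
Galois group can be added to the cohomology of given objects of $\cD$.

\head{Cohomology.}
Let $H^1(X)=\Hom(\pi(X),\F)$ be the dual of $H_1(X)$. Endomorphisms of $H_1(X)$
act on $H^1(X)$ on the right, by $v\sigma=v\circ\sigma$. In particular $H^1(X)$
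is a right $\Lambda$-module.

The letter $L$ will always denote a finite Galois extension of $\Q$ containing
the $\ell$th roots of unity, and $\Gamma$ its Galois group. A class
$v\in H^1(X)$ is \emph{defined over $L$} if it extends to a continuous
homomorphism $\pi_1(X_L)\to\F$. These classes form a submodule on which $G$
acts through $\Gamma$, and they are preserved by pullback. For a given $X$,
every class is defined over $L$ once $L$ is large enough.

A tuple $(w_1,\dots,w_r)$ in $H^1(X)$ is \emph{free over $L$} if each $w_j$ is
defined over $L$, and the $r|\Gamma|$ classes $w_jg$, $g\in\Gamma$, are
linearly independent.

\begin{prop}\label{prop:room}
Let $X_1,\dots,X_n\in\cD$, $L$ and $r\ge1$ be given. Then there exist
$Z\in\cD$, a tuple $(w_1,\dots,w_r)$ in $H^1(Z)$ which is free over $L$, and
morphisms
\[
  X_i\longleftarrow X_i'\longrightarrow Z
\]
in $\cD$, such that the pullback map
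\[
  H^1(X_i)\oplus w_1\Lambda\oplus\dots\oplus w_r\Lambda\to H^1(X_i')
\]
is injective for each $i$.
\end{prop}

\head{Two polynomials.}
Let $V(f)$ denote the set of finite critical values of a nonconstant polynomial
$f\in\Q[z]$. If $V(f)\subset\{0,1\}$, then $f:f^{-1}(T)\to T$ is an object of
$\cD$. We will obtain $Z$ in this way from a composition $f=h\circ\beta$. The
inner factor is provided by \cite{Be}:

\begin{theorem}[Belyi]\label{thm:belyi}
For any finite set $S\subset\Qbar$ there is a nonconstant $\beta\in\Q[z]$ with
$\beta(S)\cup V(\beta)\subset\{0,1\}$.
\end{theorem}

The outer factor is
\[
  h(z)=z^{d-1}(d-(d-1)z),\qquad d\ge3 .
\]
Since $h'(z)=d(d-1)z^{d-2}(1-z)$, its finite critical points are $0$ and $1$,
and both are fixed. Thus $T'=h^{-1}(T)$ maps to $T$ in two ways: by the
covering $h$, and by the inclusion $\iota$. These two maps are independent in
the following sense.

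\begin{lemma}\label{lem:indep}
Let $Q$ be a finite quotient of $\pi(T)$ of order prime to $d$. Then
\[
  (h_*,\iota_*):\pi(T')\to Q\times\pi(T)
\]
is surjective.
\end{lemma}

\head{Proof.}
The image of $h_*$ has index $d$ in $\pi(T)$, so it maps onto $Q$. Hence the
image of $\ker\iota_*$ in $Q$ is a normal subgroup. Since $\iota_*$ is
surjective, it suffices to show that this subgroup is all of $Q$.

Let $a=d/(d-1)$, so $h(a)=0$. As $1$ is only a double root of $h-1$ and
$d\ge3$, there is also a point $b\ne1$ with $h(b)=1$. Both $a$ and $b$ lie in
$T$, so small loops around them belong to $\ker\iota_*$. Neither point is
critical, so $h$ sends these loops to simple loops around $0$ and $1$. The
latter normally generate $\pi(T)$.
\qed

\head{Proof of Proposition \ref{prop:room}.}
Let $S\subset L$ be a union of $r$ disjoint free orbits of $\Gamma$. (One can
use the orbits of integer translates of a primitive element.) Choose $\beta$ as
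in Theorem \ref{thm:belyi}, and let $U=\beta^{-1}(T)\subset\A^1-S$.

Identify the $\ell$th roots of unity with $\F$. For each $p\in S$, the cover
$y^\ell=z-p$ then gives a class $w_p\in H^1(U)$ defined over $L$. It is nonzero
on a small loop around $p$, and zero on small loops around the other points of
$S$, so these classes are linearly independent. Moreover $\Gamma$ permutes the
lines $\F w_p$ through its action on $S$. Choosing one point from each orbit,
we obtain a free tuple $(w_1,\dots,w_r)$ in $H^1(U)$.

Next regard each $\pi(X_i)$ as an open subgroup of $\pi(T)$. Choose an open
normal subgroup $M\subset\pi(T)$ contained in the kernel of
$\pi(X_i)\to H_1(X_i)$ for all $i$. Let $Q=\pi(T)/M$, take $d\ge3$ prime to
$|Q|$, and set $f=h\circ\beta$. We have
\[
  V(f)=V(h)\cup h(V(\beta))=\{0,1\},
\]
so $Z=f^{-1}(T)$ belongs to $\cD$. It is an open subset of $U$, and we regard
the $w_j$ as classes on $Z$.

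The covering $\beta:Z\to T'$ is the restriction of $\beta:U\to T$. Thus
$\pi(Z)$ is the preimage of $\pi(U)$ under $\iota_*$, and by Lemma
\ref{lem:indep} the map
\[
  \pi(Z)\to Q\times\pi(U)
\]
is onto. In particular $\pi(Z)$ acts transitively on the fiber of $X_i\to T$,
so $X_i'=X_i\times_TZ$ is geometrically connected. The group $\pi(X_i')$ is the
preimage in $\pi(Z)$ of $(\pi(X_i)/M)\times\pi(U)$, and therefore it maps onto
$H_1(X_i)\times H_1(U)$. Dually, $H^1(X_i)\oplus H^1(U)$ injects into
$H^1(X_i')$.
\qed

\head{Remarks and references.}
The composition above is modeled on \cite[\S2]{DKM}, and noncritical preimages
are exploited in a similar way in \cite[\S3]{DKM}. Maps such as $h$ were used
by Wood to produce Galois invariants of dessins \cite{Wo}.

\section{Homology and the group ring}
\label{sec:ring}

In this section we prove Theorem \ref{thm:ring}. The point is that a free class
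determines a cover defined over $\Q$, which every symmetry must respect.

\begin{lemma}\label{lem:descent}
Let $X\in\cD$, let $(w_1,\dots,w_r)$ be a tuple in $H^1(X)$ which is free over
$L$, and let $W=\bigoplus w_j\Lambda$. Then there is a covering $X_W\to X$ in
$\cD$ with
\[
  \pi(X_W)=\bigcap_{w\in W}\ker w .
\]
\end{lemma}

\head{Proof.}
Extensions of the $w_j$ to $\pi_1(X_L)$ define an $\F^r$-torsor $Y\to X_L$. Let
$X_W\to X$ be the Weil restriction of $Y$ along the finite \'etale map
$X_L\to X$. It is a finite \'etale cover defined over $\Q$. Over $\Qbar$ it
becomes the fiber product, over $X$, of the $|\Gamma|$ conjugates of $Y$. This
is the $\F^{r|\Gamma|}$-torsor given by the characters $w_jg$, and it is
connected because these characters are independent.
\qed

\begin{cor}\label{cor:cyclic}
Let $\sigma\in\End(H_1|\cD)$, and let $w\in H^1(X)$ be free over $L$. Then
$w\sigma=w\mu$ for a unique $\mu\in\F[\Gamma]$.
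\end{cor}

\head{Proof.}
The module $W=w\Lambda$ is the kernel of $H^1(X)\to H^1(X_W)$, so it is
preserved by $\sigma$. It is free of rank one over $\F[\Gamma]$.
\qed

\head{Proof of Theorem \ref{thm:ring}.}
A nonzero element of $\Lambda$ has nonzero image in $\F[\Gamma]$ for some $L$,
and hence it does not annihilate a class which is free over $L$. Such classes
exist by Proposition \ref{prop:room}, so $\Lambda\to\End(H_1|\cD)$ is
injective.

Now let $\sigma\in\End(H_1|\cD)$. For each $X$, the elements of $\Lambda$ that
act on $H_1(X)$ as $\sigma_X$ form a closed set. Since $\Lambda$ is compact, it
suffices to find an element that works for finitely many given objects
$X_1,\dots,X_n$.

Choose $L$ so that every class on every $X_i$ is defined over $L$. Apply
Proposition \ref{prop:room} with $r=1$, to obtain a free class $w\in H^1(Z)$ and
inclusions
\begin{equation}\label{eq:sum}
  H^1(X_i)\oplus w\Lambda\subset H^1(X_i').
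\end{equation}
By Corollary \ref{cor:cyclic} on $Z$, we have $w\sigma=w\mu$ for some
$\mu\in\F[\Gamma]$.

We claim that $v\sigma=v\mu$ for all $v\in H^1(X_i)$. Indeed, by (\ref{eq:sum})
the class $v+w$ on $X_i'$ is also free over $L$. Hence
\[
  v\sigma+w\mu=(v+w)\sigma=v\mu'+w\mu'
\]
for some $\mu'\in\F[\Gamma]$. The components in $w\Lambda$ give $\mu'=\mu$, and
then the components in $H^1(X_i)$ give the claim. Any lift of $\mu$ to $\Lambda$
is the required element.
\qed

\head{Remarks and references.}
Adding a separating vector, as we did in passing from $v$ to $v+w$, is a
familiar device in the study of reflexive operator algebras; see e.g.\
\cite{La}. Rings such as $\End(H_1|\cD)$ are the basis of Nori's construction of
motives. The closest result we know is that of Ayoub and Barbieri-Viale, who
identify Nori's category for the much larger diagram of curves and relative
homology groups with the category of $1$-motives with torsion \cite{ABV}.

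\section{Commutators}
\label{sec:comm}

In this section we prove Theorem \ref{thm:two}. Any $\sigma\in\Aut(\pi^c|\cD)$
acts on homology, and hence determines a unit $\mu\in\Lambda$. We will show that
$\mu$ lies in $G$, and that it determines $\sigma$.

\head{Heisenberg groups.}
Given finite vector spaces $A_1$ and $A_2$ over $\F$, let $\Heis(A_1,A_2)$ be the
set $A_1\times A_2\times(A_1\otimes A_2)$ with the product
\[
  (a_1,a_2,t)\,(b_1,b_2,t')=(a_1+b_1,\;a_2+b_2,\;t+t'+a_1\otimes b_2).
\]
With the convention $[x,y]=xyx^{-1}y^{-1}$, the commutator of these two elements
is the central element $a_1\otimes b_2-b_1\otimes a_2$. This group satisfies the
identities that define $\pi^c$. For $X\in\cD$ the group $\pi(X)$ is free, so
every homomorphism $\pi^c(X)\to A_1\times A_2$ lifts to $\Heis(A_1,A_2)$.

\begin{prop}\label{prop:group}
If $\sigma\in\Aut(\pi^c|\cD)$ acts on homology by $\mu\in\Lambda$, then
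$\mu\in G$.
\end{prop}

\head{Proof.}
Fix $L$, and choose $Z\in\cD$ with a pair $(w_1,w_2)$ that is free over $L$. Let
$W=w_1\Lambda\oplus w_2\Lambda$, and let $A_j$ be the dual of $w_j\Lambda$. Then
$A_1\oplus A_2$ is a quotient of $H_1(Z)$, and each $A_j$ is free of rank one
over $\F[\Gamma]$.

Let $P=\pi^c(Z)$, let $K$ be the kernel of $P\to A_1\oplus A_2$, and let
\[
  B=K/[K,P]K^\ell .
\]
The subgroup $K$ is preserved by $\sigma$ and by $G$, and inner automorphisms of
$P$ act trivially on $B$. Thus $\sigma$ and $G$ both act on $B$. Since $K$ is the
image of $\pi^c(Z_W)$, we have a surjection $H_1(Z_W)\to B$, which respects both
actions. It follows that $\sigma$ acts on $B$ by $\mu$.

On the other hand, taking commutators of lifts to $P$ gives a map
\[
  c:A_1\otimes A_2\to B .
\]
It is equivariant for the diagonal action of $G$, and it satisfies
\[
  \sigma\,c(a_1\otimes a_2)=c(\mu a_1\otimes\mu a_2),
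\]
because $\sigma$ is represented by an automorphism of $P$. The map $c$ is
injective: a lift $P\to\Heis(A_1,A_2)$ sends $K$ into $A_1\otimes A_2$, and
induces a left inverse to $c$.

Let $\sum\mu_gg$ be the image of $\mu$ in $\F[\Gamma]$, and let $a_j$ be a free
generator of $A_j$. Our two descriptions of $\sigma$ on $B$ give
\[
  \sum_g\mu_g\;ga_1\otimes ga_2=\sum_{g,g'}\mu_g\mu_{g'}\;ga_1\otimes g'a_2 .
\]
Therefore $\mu_g^2=\mu_g$, and $\mu_g\mu_{g'}=0$ for $g\ne g'$. As $\mu$ is a
unit, its image is a single element of $\Gamma$. This holds for every $L$, so
$\mu\in G$.
\qed

\head{Automorphisms trivial on homology.}
Let $X\in\cD$, let $P=\pi^c(X)$, and let $\Phi$ be the kernel of $P\to H_1(X)$.
It is central, and is spanned by commutators together with, if $\ell=2$,
squares.

Given $u,v\in H^1(X)$, lift $(u,v)$ to a map $P\to\Heis(\F,\F)$ and restrict to
$\Phi$. We obtain a linear form $u*v:\Phi\to\F$ with
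\[
  (u*v)([x,y])=u(x)v(y)-u(y)v(x),
\]
and with $(u*v)(x^2)=u(x)v(x)$ if $\ell=2$. These formulas show that $u*v$ is
independent of the lift, bilinear in $(u,v)$, and compatible with pullback. They
also show that the forms $u*v$ separate the points of $\Phi$. Indeed, let
$(x_i)$ be a basis for $\pi(X)$ and $(u_i)$ the dual basis for $H^1(X)$. Then
$\Phi$ is spanned by the $[x_i,x_j]$ with $i<j$ (and the $x_i^2$, if $\ell=2$),
and the forms $u_i*u_j$ (and $u_i*u_i$) are dual to these elements.

An automorphism $s$ of $P$ that is trivial on $H_1(X)$ can be written as
$s(x)=\tau(x)x$, where $\tau:H_1(X)\to\Phi$ is linear. It is therefore determined
by the bilinear map
\[
  t:H^1(X)\times H^1(X)\to H^1(X),\qquad t(u,v)=(u*v)\circ\tau .
\]
Conjugation by $a$ has $\tau(x)=[a,x]$. So $s$ is inner if and only if
\begin{equation}\label{eq:inner}
  t(u,v)=\lambda(u)\,v-\lambda(v)\,u
\end{equation}
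for some linear form $\lambda$ on $H^1(X)$, namely $\lambda(u)=u(a)$.

\begin{lemma}\label{lem:pairs}
Suppose $\sigma\in\Aut(\pi^c|\cD)$ is trivial on homology. Let $s$ represent
$\sigma_X$, and fix $L$. Then one can assign a scalar $\lambda(u)$ to each free
class $u\in H^1(X)$, in such a way that (\ref{eq:inner}) holds for every free
pair $(u,v)$.
\end{lemma}

\head{Proof.}
Let $u$ be free, let $W=u\Lambda$, and let $f:X_W\to X$ be the covering of Lemma
\ref{lem:descent}. Let $s'$ represent $\sigma$ on $X_W$. Then there is an
$a\in P$ such that $s(f_*y)=a\,f_*(s'y)\,a^{-1}$ for all $y\in\pi^c(X_W)$.
Writing $s'(y)=\tau'(y)y$ and $x=f_*y$, this says that
\[
  \tau(x)=f_*(\tau'(y))\,[a,x].
\]
Since $f^*u=0$, both $u*v$ and $v*u$ vanish on $f_*(\tau'(y))$, for every
$v\in H^1(X)$. We also have $u(x)=0$. Setting $\lambda(u)=u(a)$, we find
\[
  t(u,v)(x)=\lambda(u)v(x)\quad\text{and}\quad t(v,u)(x)=-\lambda(u)v(x).
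\]
The classes that vanish on the image of $f_*$ are exactly those in $u\Lambda$.
Hence, for all $v$,
\[
  t(u,v)\equiv\lambda(u)v\quad\text{and}\quad
  t(v,u)\equiv-\lambda(u)v\pmod{u\Lambda}.
\]

Now let $(u,v)$ be a free pair. By the first congruence for $u$ and the second
for $v$, the class $t(u,v)-\lambda(u)v+\lambda(v)u$ lies in
$u\Lambda\cap v\Lambda=0$.
\qed

\begin{prop}\label{prop:trivial}
If $\sigma\in\Aut(\pi^c|\cD)$ is trivial on homology, then $\sigma=1$.
\end{prop}

\head{Proof.}
Given $X\in\cD$, choose $L$ so that all classes on $X$ are defined over $L$.
Proposition \ref{prop:room} provides $f:X'\to X$ and a free pair $(w_1,w_2)$
with
\[
  H^1(X)\oplus w_1\Lambda\oplus w_2\Lambda\subset H^1(X').
\]
Choose representatives $s$ and $s'$ for $\sigma_X$ and $\sigma_{X'}$ such that
$s\circ f_*=f_*\circ s'$. Then the bilinear map for $s$ is the restriction of the
one for $s'$, and we denote both by $t$. Let $\lambda$ be given by Lemma
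\ref{lem:pairs} on $X'$, and for $u\in H^1(X)$ set
\[
  \lambda_j(u)=\lambda(u+w_j)-\lambda(w_j),\qquad j=1,2 .
\]

For any $u,v\in H^1(X)$, we have
\[
  t(u,v)=t(u+w_1,v+w_2)-t(u+w_1,w_2)-t(w_1,v+w_2)+t(w_1,w_2),
\]
and all four pairs on the right are free. Apply (\ref{eq:inner}) to each of
them, and then repeat with $w_1$ and $w_2$ exchanged. The result is
\begin{equation}\label{eq:twice}
  t(u,v)=\lambda_1(u)v-\lambda_2(v)u=\lambda_2(u)v-\lambda_1(v)u .
\end{equation}
Since $\dim H^1(X)\ge2$, for each $u\neq0$ we can take $v$ independent of $u$,
and conclude that $\lambda_1=\lambda_2$. Since $t(u,v)$ is linear in $u$,
equation (\ref{eq:twice}) with a fixed $v\ne0$ shows that $\lambda_1$ is linear.
Thus $s$ is inner.
\qed

\head{Proof of Theorem \ref{thm:two}.}
The map is injective because $G\subset\Lambda$ acts faithfully on homology.
Given $\sigma$, Proposition \ref{prop:group} provides $g\in G$ such that
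$\rho(g)^{-1}\sigma$ is trivial on homology. By Proposition \ref{prop:trivial},
we have $\sigma=\rho(g)$.
\qed

\section{The full fundamental group}
\label{sec:full}

In this section we prove Theorem \ref{thm:main}. The passage from homology back
to $\pi$ uses a standard fact.

\begin{lemma}\label{lem:faithful}
Let $F$ be a free profinite group of finite rank $r\ge2$, and let $K$ be an open
normal subgroup. Then $Q=F/K$ acts faithfully on $H_1(K,\F)$.
\end{lemma}

\head{Proof.}
The group $H_1(K,\F)$ is the space of $1$-cycles in the Cayley graph of $Q$, and
has dimension $(r-1)|Q|+1$. A nontrivial element of $Q$ permutes the $r|Q|$
oriented edges freely. Hence the $1$-chains it fixes form a space of dimension
at most $r|Q|/2\le(r-1)|Q|$.
\qed

\head{Proof of Theorem \ref{thm:main}.}
Any $\sigma\in\Aut(\pi|\cD)$ induces an element of $\Aut(\pi^c|\cD)$. So by
Theorem \ref{thm:two}, it suffices to show that $\sigma=1$ whenever $\sigma$ is
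trivial on homology.

We begin with $T$. Let $s$ represent $\sigma_T$, and let $K$ be an open
characteristic subgroup of $\pi(T)$. A rational point of $T$ gives a splitting
$\pi_1(T)=\pi(T)\rtimes G$, and the subgroup $K\rtimes G$ defines an object
$Y\in\cD$ with $\pi(Y)=K$. Since $\sigma_Y$ is trivial on $H_1(Y)$, we can
compose $s$ with an inner automorphism to obtain an automorphism $s'$ that is
trivial on $H_1(K,\F)$. The identity
\[
  s'(xyx^{-1})=s'(x)\,s'(y)\,s'(x)^{-1},\qquad x\in\pi(T),\ y\in K,
\]
then shows that $x$ and $s'(x)$ act in the same way on $H_1(K,\F)$. By Lemma
\ref{lem:faithful}, $s'$ is the identity on $\pi(T)/K$. Thus $s$ is inner modulo
every such $K$. These subgroups form a basis of neighborhoods of the identity,
so $s$ is inner by compactness.

Now let $X\in\cD$, and regard $\pi(X)$ as an open subgroup of $\pi(T)$. Since
$\sigma_T=1$, the class $\sigma_X$ is represented by conjugation by an element
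$a$ of the normalizer $F$ of $\pi(X)$. The group $F$ is open in $\pi(T)$, hence
free of finite rank at least two. As $a$ acts trivially on $H_1(X)$, Lemma
\ref{lem:faithful} gives $a\in\pi(X)$. Therefore $\sigma_X=1$.
\qed

\head{Remarks and references.}
The injectivity of $\rho$ is a well-known consequence of \cite{Be}; the content
of Theorem \ref{thm:main} is surjectivity. The idea of recognizing inner
automorphisms of a free group from its subgroups of finite index appears in the
work of Jarden \cite{Ja} and Lubotzky \cite{Lu} on normal automorphisms.

\section{Other categories}
\label{sec:other}

In this section we prove Theorem \ref{thm:fields}, and compare our results with
those in higher dimensions. We will use the following remark: if a morphism
$Y\to X$ in $\cV$ is surjective on $\pi$, then $\sigma_Y$ determines $\sigma_X$.
This holds equally for $\pi$, $\pi^c$ and $H_1$, and it applies to every open
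immersion.

\head{Proof of Theorem \ref{thm:fields}.}
Let $\cC$ be the category of affine curves over $k$ with $\dim H_1\ge2$, and
nonconstant morphisms. Every curve has an open subset in $\cC$, so it suffices
to treat $\cC$. Now $L$ denotes a finite Galois extension of $k$ containing the
$\ell$th roots of unity.

We first check Proposition \ref{prop:room} for $\cC$. We may assume $r\ge2$.
Choose nonconstant maps $\phi_i:X_i\to\A^1$. They are all finite and \'etale
over the complement of a finite set $E$. Let $S\subset L$ be a union of $r$
disjoint free orbits of $\Gamma$, chosen to avoid $E$. Let $Z=\A^1-S$ and
$X_i'=\phi_i^{-1}(Z)$, and define $w_1,\dots,w_r$ as in \S\ref{sec:belyi}. The
group $H^1(X_i)$ injects into $H^1(X_i')$, and its classes are unramified along
$\phi_i^{-1}(S)$. The pullback of any nonzero class in $\bigoplus w_j\Lambda$ is
ramified at some point of this set. So the sum injects, as required.

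Besides Proposition \ref{prop:room}, the arguments of
\S\S\ref{sec:ring}--\ref{sec:comm} use only that the category contains the
geometrically connected finite \'etale covers of its objects, and that each
$\pi(X)$ is free of finite rank at least two. Hence Theorems \ref{thm:ring} and
\ref{thm:two} hold for $\cC$.

Finally suppose $\sigma\in\Aut(\pi|\cC)$ is trivial on homology. Any open set
$U\subset\A^1$ in $\cC$ has a rational point. The argument of \S\ref{sec:full},
with $U$ in place of $T$, shows that $\sigma$ is trivial on $U$ and on its finite
\'etale covers. Every curve contains such a cover as an open subset, so
$\sigma=1$.
\qed

\head{All varieties.}
By the Lefschetz theorem for quasiprojective varieties \cite{GM}, a general
linear curve section of a variety $X$ of positive dimension is surjective on
$\pi$. If $X$ is defined over $\Q$, the section can be chosen over $\Q$ as well.
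Consequently our three theorems also hold for all varieties over $\Q$, and for
those of dimension at most $n$, for any $n\ge1$. This includes the original
conjecture of Oda and Matsumoto.

\head{Lifts that need not be compatible.}
In the abelian-by-central theorems of \cite{Pop} and \cite{To}, one starts with a
compatible family of automorphisms of homology, and asks only that each of them
lift to the quotient of class two. For affine curves this condition is empty,
since $\pi(X)$ is free. By Theorem \ref{thm:ring} it then yields all of
$\Lambda^\times$, so the compatibility of the lifts in Theorem \ref{thm:two}
cannot be dropped.

It can be dropped once surfaces are admitted. For comparison we include the
short proof, which like \cite{PT} uses line arrangements.

\begin{prop}
Let $\cV$ be the category of varieties over $\Q$ of dimension at most two, and
let $\sigma\in\End(H_1|\cV)$. If each $\sigma_X$ lifts to an automorphism of
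$\pi^c(X)$, then $\sigma$ is a scalar multiple of an element of $G$.
\end{prop}

\head{Proof.}
As we have just seen, $\sigma$ is given by some $\mu\in\Lambda$, which is a unit.
Fix $L$, let $\sum\mu_gg$ be the image of $\mu$ in $\F[\Gamma]$, and let
$S\subset L$ be a free orbit. Consider the surface
\[
  X=\{(x,y)\in\A^2 : x,y\notin S,\ x\ne y\}.
\]
For $p\in S$, let $a_p,b_p\in H_1(X)$ be the meridians of the lines $x=p$ and
$y=p$. We have $ga_p=\chi(g)a_{gp}$ and $gb_p=\chi(g)b_{gp}$, where $\chi$ is the
cyclotomic character mod $\ell$.

The commutator in $\pi^c(X)$ is a bilinear map on $H_1(X)$, which we write
additively. If $p\ne q$, the lines $x=p$ and $y=q$ cross at a double point of the
arrangement, so $[a_p,b_q]=0$. The elements $e_p=[a_p,b_p]$ are linearly
independent. Indeed, the map $(x-p)/(y-p)$ from $X_{\Qbar}$ to $T_{\Qbar}$ sends
$a_p,b_p$ to a basis of $H_1(T)$, and kills $a_q,b_q$ for $q\neq p$.

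Given $g\ne g'$ in $\Gamma$, choose $p,q\in S$ with $gp=g'q$. Then $p\neq q$, so
$[\mu a_p,\mu b_q]=0$ because $\sigma_X$ lifts. The coefficient of $e_{gp}$ in
this commutator is $\chi(gg')\mu_g\mu_{g'}$. Hence only one coefficient $\mu_g$
is nonzero. Since $L$ was arbitrary, $\mu\in\F^\times\cdot G$.
\qed

\end{document}
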